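\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[height=8.5in,width=5.9in,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nlsum}{\sum\nolimits}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\precl}{\preceq_L}
\newcommand{\ft}[1]{\widehat{\mathbf{1}}_{#1}}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{A logarithmic dominance inequality and\\ the strong Littlewood conjecture for every $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a polynomial with integer coefficients, let $N=|f(1)|$, and let $D_N=1+z+\cdots+z^{N-1}$. We prove that for every $t>0$ the mean of $\log(1+t|f|^2)$ over the unit circle is at least that of $\log(1+t|D_N|^2)$. Integrating in $t$ gives the exact form of the \emph{strong Littlewood conjecture} (Hardy and Littlewood, 1948): among all sets of $N$ integers, arithmetic progressions minimize the $L^1$ norm of the exponential sum. This was recently obtained for sufficiently large $N$ by means of an inverse theorem. Our proof covers every $N$, takes about a page, and needs only Jensen's formula. It also shows that every other set exceeds the minimum by at least $1/288$, and it identifies the extremal sets for $L^p$ norms with $p\le 4$ and for entropy, both in $\Z$ and in $\R$.
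\end{abstract}

\section{Introduction}
Let $x$ and $y$ be bounded, nonnegative, integrable functions on a $\sigma$-finite measure space. We say that $y$ \emph{logarithmically dominates} $x$, and write $x\precl y$, if
\begin{equation}
  \label{eq:order}
  \int\log(1+tx)\le\int\log(1+ty)\qquad\text{for all } t>0.
\end{equation}
For vectors in $\R^n_+$ this holds whenever the elementary symmetric polynomials satisfy $e_k(x)\le e_k(y)$ for all $k$. Sra~\cite{sra} derived the sum-of-squared-logarithms inequality and several entropy inequalities by passing from the $e_k$ to~\eqref{eq:order} and then integrating over $t$. A single instance of~\eqref{eq:order} thus yields a whole family of sharp inequalities. The difficulty is to verify it in a case of interest.

We verify it for exponential sums. Let $\T$ be the unit circle with normalized arc length. For a set $A\subset\Z$ with $N$ elements put
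\begin{equation*}
  f_A(z):=\nlsum_{a\in A}z^a,\qquad D_N(z):=1+z+\cdots+z^{N-1},\qquad D_0:=0.
\end{equation*}
Hardy and Littlewood~\cite[p.~167]{HL} asked whether
\begin{equation}
  \label{eq:slc}
  \int_\T|f_A|\ \ge\ \int_\T|D_N|.
\end{equation}
The right side is $\frac{4}{\pi^2}\log N+O(1)$. Both~\eqref{eq:slc} and its asymptotic version are known as the \emph{strong Littlewood conjecture}~\cite{BG}. A lower bound $c\log N$ was proved in 1981 by Konyagin~\cite{kon} and by McGehee, Pigno and Smith~\cite{MPS}. The constant was improved in~\cite{steg,yab}, and Bloom and Green~\cite{BG} reached $c=0.1709\ldots$ asymptotically. In a very recent preprint, Alsalem~\cite{als} obtains~\eqref{eq:slc} for all sufficiently large $N$. His proof combines an inverse theorem for sets with small $L^1$ norm and a limiting argument along a hypothetical sequence of counterexamples.

The idea of approaching~\eqref{eq:slc} through~\eqref{eq:order} is due to Kleme\v{s}~\cite{kl1,kl2}. By comparing elementary symmetric polynomials of Toeplitz matrices, he proved $|D_N|^2\precl|f|^2$ when $f$ has $N$ \emph{consecutive} coefficients $\pm1$. He asked whether gaps can be allowed~\cite[\S3.2]{kl2}, as~\eqref{eq:slc} requires.\footnote{The integrals in~\eqref{eq:order} are also a main tool of~\cite{als}. For polynomials without gaps, the sharp $L^1$ bound has just been extended to complex coefficients of modulus at least one~\cite{weighted}.}

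We prove that $|D_N|^2\precl|f_A|^2$ for every $N$ and every $A$, and hence that~\eqref{eq:slc} always holds. More generally, progressions minimize $\int|f_A|^p$ for $0<p<2$ and maximize it for $2<p\le4$ (Corollary~\ref{cor:slc}). All other sets miss the extremum by an explicit amount that does not depend on $N$ (Theorem~\ref{thm:gap}). A passage to the real line answers a question of Christ~\cite{christ} in dimension one for $2<p\le4$ (Theorem~\ref{thm:line}).

\section{Logarithmic dominance}
For a nonnegative trigonometric polynomial $w\not\equiv0$, let $M(w):=\exp\int_\T\log w>0$ denote its geometric mean. The main result bounds the geometric mean of a sum of squares of integer polynomials in terms of their values at $z=1$ alone. Its form is modeled on~\cite[Theorem~1.1]{kl2}.

\begin{theorem}
  \label{thm:main}
  Let $f_1,\ldots,f_K\in\Z[z]$ and $t_1,\ldots,t_K>0$. Put $N_i=|f_i(1)|$, and assume that some $N_i$ is nonzero. Then,
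  \begin{equation}
    \label{eq:main}
    \int_\T\log\Bigl(\nlsum_{i=1}^K t_i|D_{N_i}|^2\Bigr)\ \le\ \int_\T\log\Bigl(\nlsum_{i=1}^K t_i|f_i|^2\Bigr).
  \end{equation}
\end{theorem}
\begin{proof}
  Let $\cS$ be the countable set of all $h\in\Z[z]$ with $h(0)\ge1$. For nonzero $q\in\Z[z]$, exactly one polynomial of the form $\pm z^{-j}q$ lies in $\cS$; call it $[q]$. Since $[q](1)=\pm q(1)$, we have
  \begin{equation}
    \label{eq:inv}
    \bigl|[q](z)\bigr|=|q(z)|\quad\text{and}\quad\bigl|1-z^{[q](1)}\bigr|=\bigl|1-z^{q(1)}\bigr|\qquad\text{for } z\in\T.
  \end{equation}
  After discarding zero polynomials and replacing $f_i$ by $[f_i]$, we may assume that all $f_i\in\cS$.

  A \emph{weight} is a function $\rho:\cS\to[0,\infty)$ of finite mass $m(\rho):=\sum_h\rho(h)$. Weights are compared pointwise, and $\delta_h$ is the unit mass at $h$. Put $\tau:=\sum_it_i\delta_{f_i}$, and define on $\T$
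  \begin{equation*}
    w:=\nlsum_h\tau(h)|h|^2,\qquad v:=\nlsum_h\tau(h)\bigl|1-z^{h(1)}\bigr|^2=|1-z|^2\nlsum_it_i|D_{N_i}|^2.
  \end{equation*}
  As $\int_\T\log|1-z|=0$, inequality~\eqref{eq:main} says that $M(v)\le M(w)$. Both sides are homogeneous of degree one in $\tau$. It therefore suffices to assume that $c:=M(w)^{1/2}<1$ and to prove that $M(v)\le1$.

  We will find a fixed point of the order-preserving map
  \begin{equation}
    \label{eq:F}
    F(\rho):=\tau+\half\nlsum_{g\ne h}\rho(g)\rho(h)\,\delta_{[g-h]},
  \end{equation}
  where the sum is over ordered pairs in $\cS$. We use twice the identity
  \begin{equation}
    \label{eq:var}
    \half\nlsum_{g\ne h}\rho(g)\rho(h)|x_g-x_h|^2=m(\rho)\nlsum_h\rho(h)|x_h|^2-\Bigl|\nlsum_h\rho(h)x_h\Bigr|^2,
  \end{equation}
  which holds for complex numbers $x_h$ that are bounded on the support of $\rho$.

  \smallskip
  \emph{Step 1: If $\rho$ has finite support, $\rho\le F(\rho)$, and $m(\rho)\le1$, then $m(\rho)\le c$.}

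  Assume $\rho\ne0$, and put $W:=\sum_h\rho(h)|h|^2$ and $G:=\sum_h\rho(h)h$. Fix $z\in\T$ and sum the inequality $\rho\le F(\rho)$ against $|h(z)|^2$. By~\eqref{eq:inv}, and by~\eqref{eq:var} with $x_h=h(z)$, this gives
  \begin{equation*}
    W\le w+m(\rho)W-|G|^2.
  \end{equation*}
  Hence $|G|^2\le w$ on $\T$. Now $G$ is a polynomial with $G(0)\ge m(\rho)$, so Jensen's formula yields
  \begin{equation*}
    \log m(\rho)\le\log G(0)\le\int_\T\log|G|\le\half\int_\T\log w=\log c.
  \end{equation*}

  \emph{Step 2: There is a weight $\rho$ with $\rho=F(\rho)$ and $m(\rho)\le c$.}

  We iterate $F$ so slowly that the mass cannot jump over the interval $(c,1]$. Let $\eta:=(1-c)/(1+m(\tau))\in(0,1)$, and define
  \begin{equation*}
    \rho_0:=0,\qquad\rho_{n+1}:=(1-\eta)\rho_n+\eta F(\rho_n).
  \end{equation*}
  Each $\rho_n$ has finite support. We claim that $\rho_n\le F(\rho_n)$ and $m(\rho_n)\le c$ for all $n$. This is clear for $n=0$. If it holds for $n$, then
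  \begin{equation*}
    \rho_n\le\rho_{n+1}\le F(\rho_n)\le F(\rho_{n+1}),\qquad m(\rho_{n+1})\le c+\eta\bigl(m(\tau)+\half\bigr)\le1,
  \end{equation*}
  and Step~1 gives $m(\rho_{n+1})\le c$. This proves the claim, and shows that $\rho_n$ increases to a weight $\rho$ of mass at most $c$. By monotone convergence $F(\rho_n)$ increases to $F(\rho)$. Passing to the limit in the recursion, we get $\rho=F(\rho)$.

  \smallskip
  \emph{Step 3: $M(v)\le1$.}

  Take $\rho$ from Step~2, write $m=m(\rho)$, and put
  \begin{equation}
    \label{eq:phi}
    \varphi(z):=\nlsum_h\rho(h)\,z^{h(1)},\qquad z\in\T.
  \end{equation}
  The exponents $h(1)$ may have either sign. We need only that $|\varphi|\le m<1$ and that the Fourier coefficients of $\varphi$ are nonnegative. Sum the equation $\rho=F(\rho)$ against $|1-z^{h(1)}|^2$. By~\eqref{eq:inv} we have $|1-z^{[g-h](1)}|=|z^{g(1)}-z^{h(1)}|$, so~\eqref{eq:var} with $x_h=z^{h(1)}$ gives
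  \begin{equation*}
    2m-2\re\varphi=v+m^2-|\varphi|^2,\qquad\text{that is,}\qquad v=|1-\varphi|^2-(1-m)^2.
  \end{equation*}
  The series for $\log(1-\varphi)$ converges uniformly, and $\int_\T\varphi^n\ge0$ for every $n$. Therefore
  \begin{equation}
    \label{eq:final}
    \log M(v)\le2\int_\T\log|1-\varphi|=-2\sum_{n=1}^\infty\frac1n\int_\T\varphi^n\le0,
  \end{equation}
  as required.
\end{proof}

\noindent\textbf{Remark.} The map~\eqref{eq:F} comes from the extremal case. Since $[D_k-D_l]=D_{|k-l|}$, for weights carried by the $D_k$ the equation $\rho=F(\rho)$ reads $\rho(D_k)=\tau(D_k)+\sum_{l\ge1}\rho(D_l)\rho(D_{l+k})$. At mass one this equation is classical. It is the steady state of star--mesh elimination in a translation-invariant electrical network on $\Z$, and it expresses the Wiener--Hopf factorization of a symmetric random walk~\cite[Ch.~XII]{feller}. The proof runs the same elimination on arbitrary integer polynomials and returns to the network through $h\mapsto h(1)$. It works because the lowest nonzero coefficient of $g-h$ again has modulus at least one.

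\subsection{Proof of the strong Littlewood conjecture}
The passage from logarithms to powers is well known~\cite{kl1,kl2,sra}. We record it in a form that keeps track of the deficit.
\begin{prop}
  \label{prop:power}
  Let $x\precl y$, and put $\Delta(t):=\int\log(1+ty)-\int\log(1+tx)$. Then,
  \begin{equation}
    \label{eq:deficit}
    \int y^\alpha=\int x^\alpha+\frac{\alpha\sin(\alpha\pi)}{\pi}\int_0^\infty\Delta(t)\,t^{-\alpha-1}dt
  \end{equation}
  for $0<\alpha<1$, and also for $1<\alpha<2$ if $\int x=\int y$. Consequently $\int x^\alpha\le\int y^\alpha$ for $0<\alpha\le1$. If $\int x=\int y$, then $\int x^\alpha\ge\int y^\alpha$ for $1\le\alpha\le2$.
\end{prop}
\begin{proof}
  For $s\ge0$ we have the representations (see~\cite[\S2.2]{sra})
  \begin{alignat*}{2}
    s^\alpha&=\frac{\alpha\sin(\alpha\pi)}{\pi}\int_0^\infty\log(1+ts)\,t^{-\alpha-1}dt,&\qquad&0<\alpha<1,\\
    s^\alpha&=\frac{\alpha\sin(\alpha\pi)}{\pi}\int_0^\infty\bigl(\log(1+ts)-ts\bigr)\,t^{-\alpha-1}dt,&&1<\alpha<2.
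  \end{alignat*}
  Each integrand has constant sign, so Tonelli's theorem gives~\eqref{eq:deficit}. The sign of $\sin(\alpha\pi)$ then gives the inequalities for $\alpha\ne1,2$. These two remaining cases follow from $\Delta\ge0$ and the expansion
  \begin{equation}
    \label{eq:taylor}
    \Delta(t)=t\int(y-x)-\frac{t^2}{2}\int(y^2-x^2)+O(t^3)
  \end{equation}
  as $t\to0$.
\end{proof}

\begin{corr}
  \label{cor:slc}
  Let $f\in\Z[z]$ and $N=|f(1)|$. Then $|D_N|^2\precl|f|^2$, and
  \begin{equation}
    \label{eq:small}
    \int_\T|f|^p\ge\int_\T|D_N|^p\qquad\text{for } 0<p\le2.
  \end{equation}
  In particular,~\eqref{eq:slc} holds for every set $A$ of $N$ integers. For such a set we also have
  \begin{equation}
    \label{eq:large}
    \int_\T|f_A|^p\le\int_\T|D_N|^p\qquad\text{for } 2\le p\le4.
  \end{equation}
\end{corr}
\begin{proof}
  Apply Theorem~\ref{thm:main} to the polynomials $1,f$ with coefficients $1,t$, and then Prop.~\ref{prop:power} with $\alpha=p/2$. Translating $A$ does not change $|f_A|$, so we may assume $f_A\in\Z[z]$. Finally, $f_A(1)=N$ and $\int_\T|f_A|^2=N=\int_\T|D_N|^2$.
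\end{proof}

\noindent\textbf{Remark.} For even integers $p$, inequality~\eqref{eq:large} is a classical rearrangement theorem~\cite{gabriel,HL}. Our argument says nothing about $p>4$. It also does not settle the variant of~\eqref{eq:slc} for $N$ arbitrary coefficients of modulus at least one, since for signed coefficients our parameter is $|f(1)|$ and not the number of terms.

\subsection{Uniqueness and a uniform gap}
Keeping two terms of the series in~\eqref{eq:final} separates the progressions from all other sets.
\begin{theorem}
  \label{thm:gap}
  Let $A$ be a set of $N$ integers that is not an arithmetic progression. Then, for every $t>0$,
  \begin{equation}
    \label{eq:gap}
    \Delta(t):=\int_\T\log(1+t|f_A|^2)-\int_\T\log(1+t|D_N|^2)\ \ge\ \frac{t^2}{9(1+t)^4}.
  \end{equation}
  Consequently $\int_\T|f_A|^p$ and $\int_\T|D_N|^p$ differ by at least $p^2|4-p^2|/864$ for $0<p\le4$. In particular,
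  \begin{equation*}
    \int_\T|f_A|\ \ge\ \int_\T|D_N|+\frac1{288}.
  \end{equation*}
\end{theorem}
\begin{proof}
  Here $N\ge3$. Translate $A$ so that its two smallest elements are $0$ and $d>0$, and put
  \begin{equation*}
    f:=f_A,\qquad g:=[f-1]=z^{-d}(f-1),\qquad u:=[f-g].
  \end{equation*}
  Since $f(1)-g(1)=1$, the polynomial $u$ is defined and $u(1)=\pm1$. If $u$ were the constant $1$, then $f-g=z^j$ for some $j\ge0$, and so $(z^d-1)f=z^{j+d}-1$. This would force $d\mid j$ and $f=D_N(z^d)$, contrary to the hypothesis. Thus $u\ne1$.

  Fix $t$, and let $M_0:=M(1+t|D_N|^2)$ and $M_1:=M(1+t|f|^2)=M_0e^{\Delta(t)}$. For $0<\lambda<1/M_1$, run the proof of Theorem~\ref{thm:main} with $\tau=\lambda\delta_1+\lambda t\delta_f$. Then $M(w)=\lambda M_1<1$ and $M(v)=\lambda M_0$. By~\eqref{eq:F}, the fixed point satisfies $\rho\ge\tau$ and $\rho([h-h'])\ge\rho(h)\rho(h')$ for $h\ne h'$. Hence
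  \begin{equation*}
    \rho(1)\ge\lambda,\qquad\rho(f)\ge\lambda t,\qquad\rho(g)\ge\lambda^2t,\qquad\rho(u)\ge\lambda^3t^2.
  \end{equation*}
  If $u(1)=1$, then $[u-1]$ vanishes at $z=1$, and~\eqref{eq:phi} gives $\int_\T\varphi\ge\rho([u-1])\ge\lambda^4t^2$. If $u(1)=-1$, then $\varphi$ contains the terms $\rho(1)z$ and $\rho(u)z^{-1}$, so $\half\int_\T\varphi^2\ge\lambda^4t^2$. In both cases~\eqref{eq:final} gives $\log(\lambda M_0)\le-2\lambda^4t^2$. Letting $\lambda\to1/M_1$, we obtain
  \begin{equation*}
    \Delta(t)\ge2t^2M_1^{-4}=2t^2M_0^{-4}e^{-4\Delta(t)}.
  \end{equation*}
  A geometric mean is at most the arithmetic mean, so
  \begin{equation*}
    M_0=M\bigl(|1-z|^2+t|1-z^N|^2\bigr)\le2(1+t).
  \end{equation*}
  Therefore $\Delta(t)\ge\kappa e^{-4\Delta(t)}$, where $\kappa:=t^2/(8(1+t)^4)\le1/128$. Either $\Delta(t)\ge\kappa$, or else $e^{-4\Delta(t)}\ge e^{-1/32}\ge8/9$. In each case~\eqref{eq:gap} follows.

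  For $\alpha\in(0,1)\cup(1,2)$ we have
  \begin{equation*}
    \int_0^\infty\frac{t^{1-\alpha}}{(1+t)^4}\,dt=\frac{\Gamma(2-\alpha)\Gamma(2+\alpha)}{6}=\frac{\pi\alpha(1-\alpha^2)}{6\sin(\alpha\pi)}.
  \end{equation*}
  So the last term of~\eqref{eq:deficit} has modulus at least $\alpha^2|1-\alpha^2|/54$, which is the stated bound when $\alpha=p/2$. The case $p=2$ is trivial, and $p=4$ follows by continuity.
\end{proof}

\subsection{Entropy and squared logarithms}
The other integral representations in~\cite{sra} now apply as well. For a probability density $x$, write
\begin{equation*}
  H_\alpha(x):=\frac1{1-\alpha}\log\int x^\alpha\quad(\alpha\ne1),\qquad H_1(x):=-\int x\log x
\end{equation*}
for its R\'enyi and Shannon entropies.
\begin{theorem}
  \label{thm:entropy}
  Let $A$ be a set of $N\ge1$ integers, and let $0<\alpha\le2$. Then,
  \begin{equation*}
    H_\alpha\bigl(|D_N|^2/N\bigr)\le H_\alpha\bigl(|f_A|^2/N\bigr),
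  \end{equation*}
  with equality if and only if $A$ is an arithmetic progression.
\end{theorem}
\begin{proof}
  For a progression, $|f_A|$ has the same distribution as $|D_N|$. For other sets and $\alpha\ne1$, use Corollary~\ref{cor:slc} and Theorem~\ref{thm:gap}. For $\alpha=1$, use
  \begin{equation*}
    -s\log s=\int_0^\infty\bigl(\log(1+ts)-s\log(1+t)\bigr)\frac{dt}{t^2}.
  \end{equation*}
  To check this for $s>0$, note that the integral over $(\varepsilon,\infty)$ equals $s\int_{\varepsilon s}^\varepsilon t^{-2}\log(1+t)\,dt$. The integrand is nonnegative for $s\le1$ and nonpositive for $s\ge1$. So for bounded probability densities $x\precl y$ on $\T$, Fubini's theorem gives
  \begin{equation}
    \label{eq:shannon}
    H_1(y)=H_1(x)+\int_0^\infty\Delta(t)\,\frac{dt}{t^2},
  \end{equation}
  with $\Delta$ as in Prop.~\ref{prop:power}. For $x=|D_N|^2/N$ and $y=|f_A|^2/N$, the last integral is positive by~\eqref{eq:gap}, applied with $t/N$ in place of $t$.
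\end{proof}

The sum-of-squared-logarithms inequality requires equal products, which here means equal geometric means. It takes the following form.
\begin{corr}
  Let $f$ be a product of cyclotomic polynomials with $f(1)=N\ge1$. Then,
  \begin{equation*}
    \int_\T(\log|f|)^2\ge\int_\T(\log|D_N|)^2=\frac{\pi^2}{6}\Bigl(1-\frac1N\Bigr).
  \end{equation*}
\end{corr}
\begin{proof}
  Substitute $s=|f|^2$ and $s=|D_N|^2$ in the identity of~\cite[\S2.1]{sra},
  \begin{equation*}
    (\log s)^2=\int_0^\infty\log\frac{(1+ts)(t+s)}{s(1+t)^2}\,\frac{dt}{t},
  \end{equation*}
  whose integrand is nonnegative. In both cases $\log s$ has mean zero, and Theorem~\ref{thm:main} compares the means of $\log(1+ts)$ and of $\log(t+s)$. This proves the inequality. The value for $D_N=(1-z^N)/(1-z)$ follows from $\log|1-e^{i\theta}|=-\sum_{n\ge1}n^{-1}\cos n\theta$ and Parseval's identity.
\end{proof}
\noindent For $N\ge3$ this sharpens the lower bound $\pi^2/12$ of Lal\'in and Sinha~\cite{LS}.

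\subsection{Several variables and real frequencies}
\begin{prop}
  Let $A$ be a set of $N$ points of $\Z^r$, with $f_A$ integrated over $\T^r$. Then the conclusions of Corollary~\ref{cor:slc} and Theorems~\ref{thm:gap} and~\ref{thm:entropy} hold for $f_A$. They also hold for a set $A$ of $N$ real numbers, with $f_A(s)=\sum_{a\in A}e^{ias}$ and with integrals replaced by the mean values $\lim_{T\to\infty}\frac1{2T}\int_{-T}^T$.
\end{prop}
\begin{proof}
  For every continuous function $\Psi$ on $\T^r$ we have
  \begin{equation*}
    \int_\T\Psi\bigl(z,z^L,\ldots,z^{L^{r-1}}\bigr)\longrightarrow\int_{\T^r}\Psi\qquad\text{as } L\to\infty,
  \end{equation*}
  since this is clear for characters and these span a dense subspace. For large $L$, the map $a\mapsto\sum_ja_jL^{j-1}$ is injective on $A+A$. The image of $A$ then has $N$ elements, and it is a progression only if $A$ is one. Apply the dominance relation, or~\eqref{eq:gap}, to this image and let $L\to\infty$ with $\Psi=\log(1+t|f_A|^2)$. The other conclusions follow from~\eqref{eq:deficit}, \eqref{eq:taylor} and~\eqref{eq:shannon} as before.

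  For $A\subset\R$, choose a basis of the group generated by $A$. This identifies $A$ with a subset of some $\Z^r$, and by the Kronecker--Weyl theorem the mean values equal the integrals over $\T^r$.
\end{proof}

\section{Subsets of the real line}
Let $\ft{E}(\xi):=\int_Ee^{-2\pi is\xi}\,ds$. Christ~\cite{christ} asked which sets $E$ of given measure maximize $\|\ft{E}\|_p$ for $p>2$, and he posed the same question for the entropy integral that arises at $p=2$. In dimension one he proved that intervals are the maximizers when $p$ is close enough to one of $4,6,8,\ldots$. Logarithmic dominance settles the entropy question and the whole range $2<p\le4$ in this dimension. By dilation we may take $|E|=1$.

\begin{theorem}
  \label{thm:line}
  Let $E\subset\R$ be measurable with $|E|=1$, and let $I=[0,1]$. Then $|\ft{I}|^2\precl|\ft{E}|^2$ on $\R$. Consequently,
  \begin{gather*}
    \|\ft{E}\|_p\ge\|\ft{I}\|_p\quad\text{for } 1<p<2,\qquad\|\ft{E}\|_p\le\|\ft{I}\|_p\quad\text{for } 2<p\le4,\\
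    H_1\bigl(|\ft{E}|^2\bigr)\ge H_1\bigl(|\ft{I}|^2\bigr).
  \end{gather*}
  Equality in any one of these three inequalities holds only if $E$ is an interval up to a null set.
\end{theorem}
\begin{proof}
  Suppose first that $E$ is a finite union of intervals with rational endpoints, and let $N$ be any multiple of their common denominator. Up to a null set, $E$ is the union of $N$ cells $[a/N,(a+1)/N]$, indexed by a set $A\subset\Z$. With $\sigma(s):=|\sin(\pi s)/(\pi s)|$ and $z=e^{-2\pi i\xi/N}$ we have
  \begin{equation*}
    |\ft{E}(\xi)|=\frac{\sigma(\xi/N)}{N}\,|f_A(z)|,\qquad|\ft{I}(\xi)|=\frac{\sigma(\xi/N)}{N}\,|D_N(z)|.
  \end{equation*}
  The relation $|D_N|^2\precl|f_A|^2$, used with $t/N^2$ in place of $t$, therefore gives
  \begin{equation*}
    \int_{-N/2}^{N/2}\log\Bigl(1+\frac{t|\ft{I}(\xi)|^2}{\sigma(\xi/N)^2}\Bigr)d\xi\le\int_{-N/2}^{N/2}\log\Bigl(1+\frac{t|\ft{E}(\xi)|^2}{\sigma(\xi/N)^2}\Bigr)d\xi.
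  \end{equation*}
  On this range $\sigma(\xi/N)\ge2/\pi$, so the integrands are bounded by fixed multiples of the integrable functions $|\ft{I}|^2$ and $|\ft{E}|^2$. Letting $N\to\infty$, we get $|\ft{I}|^2\precl|\ft{E}|^2$ by dominated convergence.

  For general $E$, choose sets $E_n$ of the above kind with $|E_n|=1$ and $|E_n\triangle E|\to0$. By Plancherel's theorem $|\ft{E_n}|^2\to|\ft{E}|^2$ in $L^1(\R)$. Since $s\mapsto\log(1+ts)$ is Lipschitz on $[0,\infty)$, the dominance passes to the limit.

  Both $|\ft{I}|^2$ and $|\ft{E}|^2$ are probability densities bounded by one. Prop.~\ref{prop:power} thus gives the norm inequalities. Formula~\eqref{eq:shannon} remains valid, now by Tonelli's theorem, and gives the entropy inequality.

  All the quantities for $I$ are finite. So equality for the entropy, or for some $p\ne4$, forces the continuous function $\Delta\ge0$ to vanish identically. By~\eqref{eq:taylor}, equality then holds for $p=4$ too. In every case, then, $\|\mathbf 1_E*\mathbf 1_E\|_2=\|\mathbf 1_I*\mathbf 1_I\|_2$. By Burchard's description of equality in the Riesz rearrangement inequality~\cite{burchard} (see~\cite[\S1.1]{christ}), the only sets of measure one with this property are intervals, up to null sets.
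\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{2pt}

\bibitem{als} A.~E. Alsalem. A proof of the inverse and strong Littlewood conjectures. arXiv:2612.03970, 2026.

\bibitem{BG} T.~F. Bloom and B.~Green. Remarks on the inverse Littlewood conjecture. \emph{Q. J. Math.}, 77(3):541--552, 2026.

\bibitem{burchard} A.~Burchard. Cases of equality in the Riesz rearrangement inequality. \emph{Ann. of Math.}, 143:499--527, 1996.

\bibitem{christ} M.~Christ. On an extremization problem concerning Fourier coefficients. arXiv:1506.00153, 2015.

\bibitem{feller} W.~Feller. \emph{An Introduction to Probability Theory and Its Applications}, volume~II. Wiley, second edition, 1971.

\bibitem{gabriel} R.~M. Gabriel. The rearrangement of positive Fourier coefficients. \emph{Proc. London Math. Soc.}, 33:32--51, 1932.

\bibitem{HL} G.~H. Hardy and J.~E. Littlewood. A new proof of a theorem on rearrangements. \emph{J. London Math. Soc.}, 23:163--168, 1948.

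\bibitem{kl1} I.~Kleme\v{s}. Finite Toeplitz matrices and sharp Littlewood conjectures. \emph{Algebra i Analiz}, 13(1):39--59, 2001.

\bibitem{kl2} I.~Kleme\v{s}. Polarization of an inequality. arXiv:0905.1426, 2009.

\bibitem{kon} S.~V. Konyagin. On the Littlewood problem. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 45:243--265, 1981.

\bibitem{LS} M.~Lal\'in and K.~Sinha. Higher Mahler measure for cyclotomic polynomials and Lehmer's question. arXiv:1106.1304, 2011.

\bibitem{MPS} O.~C. McGehee, L.~Pigno, and B.~Smith. Hardy's inequality and the $L^1$ norm of exponential sums. \emph{Ann. of Math.}, 113:613--618, 1981.

\bibitem{sra} S.~Sra. Logarithmic inequalities under an elementary symmetric polynomial dominance order. arXiv preprint, September 2015.

\bibitem{steg} J.~D. Stegeman. On the constant in the Littlewood problem. \emph{Math. Ann.}, 261:51--54, 1982.

\bibitem{yab} K.~Yabuta. A remark on the Littlewood conjecture. \emph{Bull. Fac. Sci. Ibaraki Univ. Ser. A}, 14:19--21, 1982.

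\bibitem{weighted} \emph{A weighted $L^1$ lower bound for polynomials}. Preprint, arXiv:2612.11148, 2026.

\end{thebibliography}
\end{document}
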